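\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsfonts}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand*\diff{\mathop{}\!\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Gaussian mixtures and polynomials of log-concave vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

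\begin{abstract}
A Gaussian mixture in $\R^n$ is a centered Gaussian vector whose covariance matrix is itself random. To every isotropic log-concave vector $X$ we associate an isotropic Gaussian mixture $Y$ which dominates it at the level of all polynomials: any centered vector-valued polynomial of $X$ is smaller, in the convex order, than a decoupled chaos in independent copies of $Y$, with constants independent of the dimension. We also estimate the spectrum of the random covariance of $Y$. As a consequence, we extend Lata\l a's upper bound for the moments of Gaussian polynomials to all log-concave vectors and all degrees. The inequality is dimension-free, has no logarithmic factors, and carries the optimal power of $p$ in each of its terms.
\end{abstract}

\maketitle

\section{Introduction}

A recurring problem in high-dimensional probability is to decide which properties of the Gaussian measure are consequences of convexity alone. Recall that a random vector $X$ in $\R^n$ is log-concave if it has a density $e^{-V}$ with $V:\R^n\to(-\infty,\infty]$ convex, and isotropic if it has mean zero and covariance $I$. Eskenazis, Nayar and Tkocz \cite{ENT18} carried a number of Gaussian inequalities over to other laws by conditioning on a random variance. We use the multivariate form of their notion.

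\begin{definition}
A random vector $Y$ in $\R^n$ is a Gaussian mixture with mixing matrix $\tau$ if it is distributed as $\tau^{1/2}G$, where $\tau$ is a random positive semidefinite matrix and $G$ is an independent standard Gaussian vector.
\end{definition}

Few log-concave vectors are of this form. Our aim is to show that, for upper bounds on polynomials, every one of them can nevertheless be replaced by a Gaussian mixture, and to derive optimal moment inequalities in this way. Throughout, $C,c$ are positive universal constants and $C_d,c_d$ depend only on $d$. For a real random variable, $\|\cdot\|_p$ is its $L_p$ norm.

\subsection{Sharp moment inequalities for polynomials}

Let $T\in(\R^n)^{\otimes k}$ and let $\cP=\{B_1,\ldots,B_m\}$ be a partition of $\{1,\ldots,k\}$. Write $|\cP|=m$ and
$$\|T\|_\cP=\sup\big\{\langle T,x_1\otimes\cdots\otimes x_m\rangle:\ x_l\in(\R^n)^{\otimes B_l},\ |x_l|\leq1\big\}.$$
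The partition with one block gives the Hilbert--Schmidt norm $\|T\|_\HS$. Lata\l a \cite{Lat06} proved that for independent standard Gaussian vectors $G_1,\ldots,G_k$ and $p\geq2$,
\begin{equation}\label{eq:latala}
\|T(G_1,\ldots,G_k)\|_p\leq C_k\sum_\cP p^{|\cP|/2}\|T\|_\cP,
\end{equation}
and that this bound can be reversed. Adamczak and Lata\l a \cite{AL12} found its analogue for independent exponential variables. Adamczak and Wolff \cite{AW15} extended the upper bound to arbitrary polynomials of vectors satisfying a logarithmic Sobolev inequality. A general log-concave vector has neither independent coordinates nor such an inequality.

Our first result says that the only change needed for log-concave vectors is a factor $\sqrt p$ for each block consisting of a single index. Denote the number of such blocks of $\cP$ by $s(\cP)$.

\begin{theorem}\label{thm:moments}
Let $X$ be an isotropic log-concave vector in $\R^n$ and $f:\R^n\to\R$ a polynomial of degree $d$. Then, for every $p\geq2$,
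\begin{equation}\label{eq:moments}
\|f(X)-\E f(X)\|_p\leq C_d\sum_{k=1}^d\sum_\cP p^{\frac{|\cP|+s(\cP)}{2}}\,\big\|\E\nabla^kf(X)\big\|_\cP,
\end{equation}
where $\cP$ runs over the partitions of $\{1,\ldots,k\}$.
\end{theorem}

All the exponents in \eqref{eq:moments} are optimal (Remark \ref{rem:sharp}). For instance, a cubic with $\E\nabla f(X)=0$, $\E\nabla^2f(X)=0$ and $\nabla^3f=T$ satisfies
$$\|f(X)-\E f(X)\|_p\leq C\Big(\sqrt p\,\|T\|_\HS+p^{3/2}\sup_{|u|=1}\|T(u,\cdot,\cdot)\|_\HS+p^3\sup_{|u|=|v|=|w|=1}T(u,v,w)\Big).$$
The single example $f(x)=|x|^2$ gives
\begin{equation}\label{eq:shell}
\mathbb P\big(\big||X|^2-n\big|\geq t\big)\leq2\exp\big(-c\min\{t^2/n,\sqrt t\}\big),\qquad t>0.
\end{equation}
This contains the large deviation theorem of Paouris \cite{Pao06} and the thin-shell theorem of Klartag and Lehec \cite{KL25}, and it sharpens the upper tail bound of Gu\'edon and Milman \cite{GM11}.

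The case $p=2$ of Theorem \ref{thm:moments} is known from recent work. Chen and Klartag \cite{CK26} found the sharp thin-shell constant and Letwin \cite{Let26} treated all quadratic forms. The Kannan--Lov\'asz--Simonovits conjecture, that is, the Poincar\'e inequality with a universal constant, was then proven in \cite{SZ26}, \cite{BKL26}, \cite{BK26}; see also E.~Milman's proof \cite{Mil26}. Iterating the Poincar\'e inequality as in \cite{AW15} gives \eqref{eq:moments} with $k$ in place of $s(\cP)$. It cannot give the Gaussian range of \eqref{eq:shell}, since it also holds for rotationally invariant laws whose radius has exponential fluctuations of unit size around $\sqrt n$. Zhang's comparison of weak and strong moments \cite{Zha26} is valid for all $p$, but concerns norms and does not bound their centered moments. Our proof does not use any of these theorems, although it shares with \cite{CK26}, \cite{Let26} and \cite{Mil26} the use of the moment map.

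\subsection{Domination by Gaussian mixtures}

For integrable random vectors $U,V$ we write $U\prec V$ if $\E\Phi(U)\leq\E\Phi(V)$ for every convex function $\Phi$. Theorem \ref{thm:moments} rests on the following comparison.

\begin{theorem}\label{thm:dom}
For every isotropic log-concave vector $X$ in $\R^n$ there is an isotropic Gaussian mixture $Y$ such that, for all $d,N\geq1$ and every polynomial map $f:\R^n\to\R^N$ of degree $d$,
\begin{equation}\label{eq:dom}
f(X)-\E f(X)\ \prec\ \sum_{k=1}^dC^{k^2}\big(\E\nabla^kf(X)\big)(Y_1,\ldots,Y_k),
\end{equation}
where $Y_1,\ldots,Y_d$ are independent copies of $Y$.
\end{theorem}

When $X$ is Gaussian, this follows by iterating the Maurey--Pisier inequality \cite{Pis86},
\begin{equation}\label{eq:MP}
F(G)-\E F(G)\prec\frac\pi2\nabla F(G)G',
\end{equation}
where $G'$ is an independent copy of $G$. The main point of Theorem \ref{thm:dom} is that the mixing matrices of $Y_1,\ldots,Y_d$ are independent of each other. We achieve this through a decoupling inequality for plurisubharmonic functions (Proposition \ref{prop:dec}), which is the principal new tool of the paper.

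Since the convex order controls every norm, we obtain an extension to all degrees of the comparison of Eldan and Lehec \cite{EL14} between the norms of log-concave and Gaussian vectors.

\begin{corollary}\label{cor:norms}
In the setting of Theorem \ref{thm:dom}, every norm on $\R^N$ satisfies
$$\E\|f(X)-\E f(X)\|\leq C_d\sum_{k=1}^d(\log en)^{k/2}\,\E\big\|\big(\E\nabla^kf(X)\big)(G_1,\ldots,G_k)\big\|.$$
\end{corollary}

The power of the logarithm is attained by a tensor product of independent exponential vectors in the $\ell_\infty$ norm. Theorem \ref{thm:dom} is proven in Section \ref{sec:dom}.

The mixture $Y$ does not detect whether particular marginals of $X$ have light tails. Accordingly, Theorem \ref{thm:moments} is optimal over the class of isotropic log-concave vectors, but not for each member of it. Optimal concentration for each member is the subject of the infimum convolution conjecture of Lata\l a and Wojtaszczyk \cite{LW08}, which we do not settle. It suggests the following.

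\begin{question}
Does \eqref{eq:dom} remain true, with constants depending only on $d$, if $Y_1,\ldots,Y_d$ are replaced by independent copies of $X$?
\end{question}

\subsection{The spectrum of the mixing matrix}

The mixing matrix in Theorem \ref{thm:dom} is the Stein kernel given by the moment map \cite{Fat19}. For a vector of independent centered exponential variables it is diagonal, with independent standard exponential entries. The next theorem shows that the general case is not much worse. Let $\lambda_1(A)\geq\lambda_2(A)\geq\cdots$ be the eigenvalues of a positive semidefinite matrix $A$, followed by zeros, and let $A_F$ be the compression of $A$ to a subspace $F$.

\begin{theorem}\label{thm:spec}
The mixing matrix $\tau$ in Theorem \ref{thm:dom} can be chosen so that, for every matrix $\Sigma\geq0$, every subspace $F\neq\{0\}$ and all $r\geq1$, $q\geq2$, $j\geq1$,
\begin{align}
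\E\tr(\Sigma^{1/2}\tau\Sigma^{1/2})^r&\leq r^r\tr\Sigma^r,\label{eq:schatten}\\
\|\lambda_j(\tau_F)\|_q&\leq C\big(\log(e\dim F)+q/j\big),\label{eq:eigen}\\
\|\tr(\tau\Sigma)\|_q&\leq C\big(\tr\Sigma+q\log q\,\|\Sigma\|_\op\big).\label{eq:trace}
\end{align}
\end{theorem}

Second moment bounds of the type \eqref{eq:schatten} underlie \cite{CK26} and \cite{Let26}, and an exponential moment bound for $\lambda_1(\tau)$ is noted in \cite{Mil26}. What we need beyond these is the factor $1/j$ in \eqref{eq:eigen}, which says that each additional large eigenvalue has its own cost in probability. Theorem \ref{thm:spec} is proven in Section \ref{sec:spec} and Theorem \ref{thm:moments} in Section \ref{sec:mom}.

\section{The mixing matrix and its basic properties}\label{sec:basic}

Call an isotropic log-concave vector \emph{regular} if $V$ is smooth, $\nabla^2V\geq\e I$ for some $\e>0$, and each derivative of $V$ of order at least two is bounded. Every isotropic log-concave vector is a limit of regular ones, in law and with all moments. Indeed, one conditions on a large ball, adds a small Gaussian vector, multiplies the density by $e^{-\e|x|^2}$ and restores isotropy.

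It suffices to prove all our results for regular vectors. By \eqref{eq:schatten}, the mixing matrices of an approximating sequence converge along a subsequence, in law and with all moments. All the asserted inequalities then pass to the limit, because the convex order can be tested on Lipschitz functions. From now on $X$ is regular.

By the theorem of Cordero-Erausquin and Klartag \cite{CK15}, there is a convex function $\varphi$ such that $\diff\nu=e^{-\varphi}\diff z$ is a probability measure and $x(z)=\nabla\varphi(z)$ pushes $\nu$ forward to the law of $X$. We realize $X$ as the function $x$ on $(\R^n,\nu)$ and define
$$\tau=\nabla^2\varphi,\qquad Y=\tau^{1/2}G.$$
The function $\varphi$ is smooth, $\tau$ lies between two positive multiples of $I$, and $\E\tau=I$. Thus $\tau$ is a complete Riemannian metric on $\R^n$. Let $D_1,\ldots,D_n$ be the derivatives along the orthonormal frame formed by the columns of $\tau^{-1/2}$. Let $\operatorname{div}$ be the divergence with respect to $\nu$ and let $\cL=\operatorname{div}(\tau^{-1}\nabla\,\cdot)$ be the weighted Laplacian. These operators act entrywise on vectors and matrices. Clearly
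\begin{equation}\label{eq:Dx}
\sum_iD_ix\,(D_ix)^T=\tau.
\end{equation}
Two consequences of the convexity of $V$ are essential. The Bakry--\'Emery Ricci curvature of $\cL$ is at least $1/2$, and
\begin{equation}\label{eq:Ltau}
\cL\tau\geq\sum_i(D_i\tau)\tau^{-1}(D_i\tau)-\tau.
\end{equation}
These facts go back to Kolesnikov \cite{Kol14} and Klartag \cite{Kla14}. They can all be found, in this form, in \cite[Sections~2 and~3]{Mil26}.

Say that a smooth function is \emph{tame} if it and each of its derivatives grow at most polynomially. Then $\varphi$ is tame. To see this, use the equation $\log\det\nabla^2\varphi=V(\nabla\varphi)-\varphi$, whose right-hand side is bounded and has gradient $O(1+|z|)$. After rescaling the ball of radius $(1+|z|)^{-1}$ around $z$ to unit size, the interior $C^{2,\alpha}$ estimate \cite{Caf90} and Schauder estimates apply uniformly in $z$. They give $|\nabla^{2+j}\varphi(z)|=O((1+|z|)^j)$. As $\nu$ has Gaussian tails, tame functions can be integrated by parts freely.

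Let $P_t=e^{t\cL}$ and let $(z_t)_{t\geq0}$ be the stationary reversible diffusion generated by $\cL$. The curvature bound implies that the law of $(z_0,z_t)$ tends to $\nu\otimes\nu$ as $t\to\infty$. It also yields the derivative formulas of Bismut and Elworthy--Li (see \cite[Section~2.2]{Wan14}). There are a Brownian motion $(B_t)$ in $\R^n$, independent of $z_0$, and adapted matrices $W_t$ with $\|W_t\|_\op\leq e^{-t/2}$ such that, for $h\in C_c^\infty$,
\begin{equation}\label{eq:bismut}
DP_th(z_0)=\E\big[W_t\,Dh(z_t)\,\big|\,z_0\big]=\E\Big[h(z_t)\,\frac1{\sqrt2}\int_0^t\ell(s)W_s\diff B_s\,\Big|\,z_0\Big].
\end{equation}
Here $Dh=(D_ih)_i$ and $\ell$ is any continuous function with $\int_0^t\ell=1$. The first equality extends to tame $h$ by truncation.

For functions of $(z,z')\in\R^n\times\R^n$, a prime on an operator means that it acts on $z'$. If $\Theta(z,z')$ is a tame function, and $U(z,z')$ is a tame vector field in the variable $z$ with components $U_i$ in our frame, then
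\begin{equation}\label{eq:twopoint}
\frac{\diff}{\diff t}\E\Theta=\E\cL'\Theta=\E\cL\Theta,\qquad
\E\operatorname{div}U=-\E\sum_{i,j}W_t^{ij}D_j'U_i,
\end{equation}
where all functions are evaluated at $(z_0,z_t)$. For compactly supported products of a function (or field) of $z$ and a function of $z'$, these identities follow from reversibility, integration by parts and \eqref{eq:bismut}. Sums of such products approximate compactly supported smooth functions in $C^2$, and a cutoff gives the general case.

We close this section with a version of \eqref{eq:MP} for $X$. The semigroup argument is modeled on that of Ivanisvili, van Handel and Volberg \cite{IHV20} for the discrete cube.

\begin{lemma}\label{lem:MP}
For every polynomial map $f$ we have $f(X)-\E f(X)\prec\frac{\pi}{\sqrt2}\nabla f(X)\tau^{1/2}G$, where $X$ and $\tau$ are evaluated at the same point of $(\R^n,\nu)$.
\end{lemma}

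\begin{proof}
Take $\ell(s)=e^s/(e^t-1)$ and put $\beta_t=2^{-1/2}\int_0^t\ell(s)W_s\diff B_s$. The quadratic covariation matrix $[\beta_t]$ of this integral is at most $c_t^2I$, where $c_t=(2(e^t-1))^{-1/2}$. Add to $\beta_t$ a conditionally Gaussian vector of covariance $c_t^2I-[\beta_t]$. The exponential martingale shows that the sum has law $N(0,c_t^2I)$ given $z_0$. Hence $\beta_t\prec c_tG$ conditionally on $z_0$.

Let $F=f\circ x$ and $F_t(z)=\E[DF(z_0)\beta_t/c_t\,|\,z_t=z]$. By Jensen's inequality and \eqref{eq:Dx}, we have $F_t\prec\nabla f(X)\tau^{1/2}G$. For $h\in C_c^\infty$, formula \eqref{eq:bismut} gives
$$\E[(F-\E F)h]=\int_0^\infty\E\big[DF\cdot DP_th\big]\diff t=\int_0^\infty c_t\,\E[F_th]\diff t.$$
Thus $F-\E F=\int_0^\infty c_tF_t\diff t$. Since $\int_0^\infty c_t\diff t=\pi/\sqrt2$, another use of Jensen's inequality finishes the proof.
\end{proof}

\section{Convex domination}\label{sec:dom}

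Lemma \ref{lem:MP} cannot be iterated as it stands, since $\tau$ depends on $X$ and its large eigenvalues may be aligned with $\nabla f(X)$. We show that $\tau$ can be replaced by an independent copy $\tau'$, provided that $X$ is perturbed in complex directions. Let $\Gamma,\Gamma'$ be independent copies of $G+iG'$, independent of everything else. Their law is invariant under unitary maps.

\begin{proposition}\label{prop:dec}
Let $\Psi:\C^n\times\C^n\to\R$ be a tame plurisubharmonic function. For $\alpha\geq2$ and $\beta>0$,
$$\E\Psi\big(X+(\alpha\tau)^{1/2}\Gamma,\,(\beta\tau)^{1/2}\Gamma'\big)\leq\E\Psi\big(X+(e^{32}\alpha\tau)^{1/2}\Gamma,\,(e^{32}\beta\tau')^{1/2}\Gamma'\big),$$
where $\tau'$ is a copy of $\tau$ independent of $(X,\tau)$.
\end{proposition}

\begin{proof}
For $x\in\C^n$ and real positive definite matrices $\sigma,\sigma'$, set
$$g(x,\sigma,\sigma')=\E\Psi(x+\sigma^{1/2}\Gamma,\sigma'^{1/2}\Gamma').$$
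We write $\partial_{(a,H,K)}$ for its directional derivatives. For $a\in\R^n$, the heat equation gives
\begin{equation}\label{eq:heat}
2\partial_{(0,aa^T,0)}g=\big(\partial_{(a,0,0)}^2+\partial_{(ia,0,0)}^2\big)g\geq0.
\end{equation}
So $g$ is nondecreasing in $\sigma$, and likewise in $\sigma'$.

Now let $H,K$ be real symmetric matrices, $S=\sigma^{-1/2}H\sigma^{-1/2}$ and $S'=\sigma'^{-1/2}K\sigma'^{-1/2}$. The function
$$\C\ni\lambda\longmapsto\E\Psi\big(x+\lambda a+\sigma^{1/2}e^{\lambda S/2}\Gamma,\ \sigma'^{1/2}e^{\lambda S'/2}\Gamma'\big)$$
is subharmonic. By unitary invariance it equals $g(x+\lambda a,\sigma^{1/2}e^{sS}\sigma^{1/2},\sigma'^{1/2}e^{sS'}\sigma'^{1/2})$ with $s=\operatorname{Re}\lambda$. Its Laplacian at $0$ is therefore a nonnegative quadratic form in $(a,H,K)$, namely
$$Q(a,H,K)=\big(\partial_{(a,H,K)}^2+\partial_{(ia,0,0)}^2+\partial_{(0,H\sigma^{-1}H,K\sigma'^{-1}K)}\big)g.$$
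On two directions belonging to different arguments of $g$, the associated bilinear form is simply the mixed second derivative of $g$.

Define
$$\Theta(z,z')=g\big(x(z),\alpha\tau(z),\beta\tau(z')\big),\qquad m(t,\alpha,\beta)=\E\Theta(z_0,z_t),$$
and let $u=\alpha\partial_\alpha m\geq0$ and $v=\beta\partial_\beta m\geq0$. We claim that
\begin{equation}\label{eq:claim}
\partial_tm\geq-16e^{-t/2}(u+v).
\end{equation}
Consider the families of random directions, indexed by $i=1,\ldots,n$,
$$\mathbf a_i=(D_ix(z_0),0,0),\quad \mathbf h_i=(0,\alpha D_i\tau(z_0),0),\quad \mathbf k_i=(0,0,\beta D_i\tau(z_t)),\quad\tilde{\mathbf k}_i=\sum_jW_t^{ij}\mathbf k_j.$$
On such families use the semi-inner product defined by $\|\mathbf b\|^2=\E\sum_iQ(\mathbf b_i)$, where $Q$ is taken at the point $(x(z_0),\alpha\tau(z_0),\beta\tau(z_t))$. With $\e=e^{-t/2}$ we have $\|\tilde{\mathbf k}\|\leq\e\|\mathbf k\|$. Moreover, \eqref{eq:Dx} and \eqref{eq:heat} give $\|\mathbf a\|^2=2u/\alpha\leq u$.

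By the chain rule, \eqref{eq:Ltau} and the monotonicity of $g$, we have $\E\cL'\Theta\geq\|\mathbf k\|^2-v$. Applying \eqref{eq:twopoint} with $U_i=D_i\Theta$, we obtain
\begin{equation}\label{eq:k}
\|\mathbf k\|^2-v\leq\partial_tm=-\langle\mathbf a+\mathbf h,\tilde{\mathbf k}\rangle.
\end{equation}
Next take only the part of this vector field that comes from the second argument, $U_i=\partial_{\mathbf h_i}g$. Its divergence is $\partial_{(0,\alpha\cL\tau,0)}g+\sum_i\partial_{\mathbf h_i}\partial_{\mathbf a_i+\mathbf h_i}g$. So \eqref{eq:Ltau} and \eqref{eq:twopoint} give
\begin{equation}\label{eq:h}
\|\mathbf h\|^2-u+\langle\mathbf a,\mathbf h\rangle\leq\E\operatorname{div}U=-\langle\mathbf h,\tilde{\mathbf k}\rangle.
\end{equation}
If $\e\geq1/2$, then \eqref{eq:claim} follows from $\partial_tm\geq-v$. Suppose that $\e<1/2$ and put $w=\sqrt{u+v}$. By the Cauchy--Schwarz inequality, \eqref{eq:k} and \eqref{eq:h} imply
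$$\|\mathbf k\|\leq w+\tfrac12\big(\|\mathbf a\|+\|\mathbf h\|\big),\qquad\|\mathbf h\|\leq w+\|\mathbf a\|+\tfrac12\|\mathbf k\|.$$
Since $\|\mathbf a\|\leq w$, we find $\|\mathbf k\|\leq\frac{10}3w$ and $\|\mathbf a\|+\|\mathbf h\|\leq\frac{14}3w$. The equality in \eqref{eq:k} now gives $|\partial_tm|\leq16\e w^2$, which proves \eqref{eq:claim}.

Consequently $t\mapsto m(t,c(t)\alpha,c(t)\beta)$ is nondecreasing for $c(t)=\exp(32(1-e^{-t/2}))$. Its value at $0$ and its limit at infinity are the two sides of the asserted inequality.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:dom}.}
Write $X_\alpha=X+(\alpha\tau)^{1/2}\Gamma$, and let $Z_1,Z_2,\ldots$ be independent copies of $\tau^{1/2}\Gamma$, independent of $(X,\tau,\Gamma)$. We first show that for $\alpha\geq2$, $\alpha'=e^{32}\alpha$ and every holomorphic polynomial map $F:\C^n\to\C^N$,
\begin{equation}\label{eq:step}
F(X_\alpha)-\E F(X)\prec\pi\sqrt{\alpha'}\,\nabla F(X_{\alpha'})Z_1.
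\end{equation}
Let $R=\nabla F(X_\alpha)\tau^{1/2}\Gamma'$. By the mean value property, averaging a holomorphic polynomial of $X_\alpha$ over $\Gamma$ returns its value at $X$. Hence \eqref{eq:MP}, applied to the real and imaginary parts of $\Gamma$, gives $F(X_\alpha)-F(X)\prec\frac\pi2\sqrt\alpha R$. For the same reason, $\nabla F(X)\tau^{1/2}\operatorname{Re}\Gamma'$ is a conditional expectation of $R$, so Lemma \ref{lem:MP} gives $F(X)-\E F(X)\prec\frac\pi{\sqrt2}R$. For $a,b>0$, the relations $U\prec aR$ and $V\prec bR$ imply $U+V\prec(a+b)R$. As $R$ is centered and $\alpha\geq2$, we conclude that
$$F(X_\alpha)-\E F(X)\prec\pi\sqrt\alpha\,R.$$
It suffices to test \eqref{eq:step} on mollified Lipschitz convex functions $\Phi$. For these, $\Psi(\zeta,y)=\Phi(\nabla F(\zeta)y)$ is tame, and it is plurisubharmonic because it is a convex function of a holomorphic map. Proposition \ref{prop:dec} with $\beta=\pi^2\alpha$ yields \eqref{eq:step}.

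Extend $f$ holomorphically and put $T_k=\E\nabla^kf(X)$ and $\alpha_j=2e^{32j}$. We have $f(X)\prec f(X_{\alpha_0})$. Apply \eqref{eq:step} to $f$. Then, conditionally on $Z_1$, apply it to the polynomial $\nabla f(\cdot)Z_1$, whose mean at $X$ is $T_1(Z_1)$, and continue in this way. After $d$ steps,
$$f(X)-\E f(X)\prec\sum_{k=1}^db_kT_k(Z_1,\ldots,Z_k),\qquad b_k=\prod_{j=1}^k\pi\sqrt{\alpha_j}.$$

It remains to return to real vectors. The real and imaginary parts of $Z_j$ both have the law of $Y$. By convexity, $Z_j\prec2\omega_jY_j$, where the $\omega_j$ are independent and uniform on $\{1,i\}$. The sum above is affine in each $Z_j$, so we may make these replacements one at a time. Taking real parts,
$$f(X)-\E f(X)\prec\sum_{k=1}^d2^kb_k\operatorname{Re}(\omega_1\cdots\omega_k)\,T_k(Y_1,\ldots,Y_k).$$
Since the $Y_j$ are symmetric, the joint law of the vectors $T_k(Y_1,\ldots,Y_k)$ is invariant under all changes of their signs. The contraction principle thus allows us to replace the coefficients by any upper bounds for their absolute values, and $2^kb_k\leq C^{k^2}$.
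\hfill$\Box$

\section{Spectral estimates}\label{sec:spec}

Let $M$ be a tame symmetric matrix-valued function lying between two positive multiples of the identity. We call $M$ a \emph{weight of order $\kappa$} if
\begin{equation}\label{eq:weight}
\cL M\geq\sum_i(D_iM)M^{-1}(D_iM)-\kappa M.
\end{equation}
By \eqref{eq:Ltau}, $\tau$ is a weight of order $1$. Orders add under tensor products, as the cross terms on the two sides of \eqref{eq:weight} coincide. If $B$ is a constant injective matrix, then $B^TMB$ has the same order as $M$, because $M^{-1}\geq B(B^TMB)^{-1}B^T$. In particular, the exterior power $\wedge^j\tau_F$ is a weight of order $j$.

The proof of the next lemma combines the matrix logarithmic Sobolev inequality of Li, Junge and LaRacuente \cite{LJL20}, whose short proof we include, with a differentiation of optimized Schatten norms in the manner of Beigi and King \cite{BK16}.

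\begin{lemma}\label{lem:growth}
If $M$ is a weight of order $\kappa$, then $\E\tr M^r\leq r^{\kappa r}\tr(\E M)^r$ for all $r\geq1$. If $M$ is scalar, then $r^{-\kappa}\|M\|_r$ is nonincreasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
For a tame matrix function $\rho$, bounded above and below, let
$$\mathcal I(\rho)=\E\sum_i\tr(D_i\rho\,D_i\log\rho)=\E\sum_iJ(\rho,D_i\rho),\qquad J(\rho,H)=\int_0^\infty\tr\big(H(\rho+s)^{-1}\big)^2\diff s.$$
The function $J$ is a nonnegative quadratic form in $H$ and is jointly convex in $(\rho,H)$ by a theorem of Lieb \cite{Lie73}. Hence \eqref{eq:bismut} gives $\mathcal I(P_t\rho)\leq e^{-t}\mathcal I(\rho)$, and
\begin{equation}\label{eq:lsi}
\E\tr(\rho\log\rho)-\tr(\E\rho\log\E\rho)=\int_0^\infty\mathcal I(P_t\rho)\diff t\leq\mathcal I(\rho).
\end{equation}

Let $S$ be a weight of order $\kappa$ and $r>0$. Multiply \eqref{eq:weight} by $S^{r-1}$, take the trace and integrate by parts. Writing $s_a$ for the eigenvalues of $S$ and taking entries in its eigenbasis, we get
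$$\E\sum_{i,a,b}(D_iS)_{ab}^2\,\frac{s_a^r-s_b^r}{s_a-s_b}\cdot\frac{s_a+s_b}{2s_as_b}\leq\kappa\,\E\tr S^r.$$
The last fraction is at least $(\log s_a-\log s_b)/(s_a-s_b)$. Therefore
\begin{equation}\label{eq:fisher}
\mathcal I(\rho)\leq\kappa r\qquad\text{for }\rho=S^r/\E\tr S^r.
\end{equation}
In the scalar case $\frac{\diff}{\diff r}\log\|S\|_r=r^{-2}\E\rho\log\rho\leq\kappa/r$, which is the second assertion.

For the first one, given a square matrix $B$ with $\|B\|_\HS=1$, put $S=B^TMB$ and
$$\psi(r,B)=\frac1r\log\frac{\E\tr S^r}{\tr(\E S)^r},\qquad\psi(r)=\max_B\psi(r,B).$$
Both $\psi(r,B)$ and $\partial_r\psi(r,B)$ are jointly continuous for $r\geq1$. So $\psi$ is locally Lipschitz, and $\psi'(r)=\partial_r\psi(r,B)$ at a maximizer $B$ for almost every $r$. The value $\psi(r,B)$ depends only on $BB^T$, so we may replace a maximizer by an injective rectangular matrix. Then $S$ is a weight of order $\kappa$. Since $\psi(r,B)$ is invariant under scaling of $B$, it is stationary under $B\mapsto B(I+\e H)$ for every symmetric $H$. This means that $\E\rho=(\E S)^r/\tr(\E S)^r$, with $\rho$ as in \eqref{eq:fisher}. It follows from \eqref{eq:lsi} and \eqref{eq:fisher} that
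$$\partial_r\psi(r,B)=\frac1{r^2}\Big(\E\tr(\rho\log\rho)-\tr(\E\rho\log\E\rho)\Big)\leq\frac\kappa r.$$
As $\psi(1)=0$, we obtain $\psi(r)\leq\kappa\log r$. Take $B$ proportional to the identity.
\end{proof}

The order of a weight does not prevent all of its eigenvalues from being large simultaneously. For $\tau$, this is excluded by a volume argument.

\begin{lemma}\label{lem:det}
For every subspace $F$ of dimension $j$ we have $\E\det\tau_F\leq C^j$.
\end{lemma}

\begin{proof}
The orthogonal projection $x_F$ of $x$ is isotropic and log-concave in $F$. Let $K\subset F$ be the convex body with support function $\theta\mapsto\|\langle\theta,x_F\rangle\|_j$. We use two standard volume estimates (see \cite{BGVV14}). The first is $|K|\leq C^j$, from \cite{Pao06}. The second is the Bourgain--Milman inequality $|K||K^\circ|\geq(c/j)^j$. Also, a $\frac12$-net of $K^\circ$ with at most $5^j$ points shows that $\E\|x_F\|_K^j\leq10^j$.

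Write $z=(z_F,z^\perp)$ and let $h$ be the conditional density of $z_F$ given $z^\perp$. It is log-concave and $\nabla h=-x_Fh$. Put $R=\E[\|x_F\|_K\,|\,z^\perp]$. The anisotropic Sobolev inequality, Jensen's inequality and the bound $\int h\log h\geq\log\max h-j$ for log-concave densities give
$$R=\int_F\|\nabla h\|_K\geq j|K^\circ|^{1/j}\|h\|_{L_{j/(j-1)}(F)}\geq\frac je\,|K^\circ|^{1/j}(\max h)^{1/j}.$$
Thus $h\leq(CR)^j$.

Consider the probability density $\gamma(y)=(2|K|)^{-1}\max\{1,\|y\|_K\}^{-2j}$ on $F$. For fixed $z^\perp$, the map $z_F\mapsto x_F$ is a diffeomorphism with Jacobian $w=\det\tau_F$. Hence $\E[w\gamma(x_F)/h]=1$. By H\"older's inequality,
$$\big(\E w^{1/4}\big)^{4/3}\leq\E\big(h/\gamma(x_F)\big)^{1/3}\leq C^j\,\E\big[R^{j/3}\max\{1,\|x_F\|_K\}^{2j/3}\big]\leq C^j.$$
Finally, $w$ is a scalar weight of order $j$, so $\E w\leq4^j\|w\|_{1/4}$ by Lemma \ref{lem:growth}.
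\end{proof}

\noindent{\it Proof of Theorem \ref{thm:spec}.}
Inequality \eqref{eq:schatten} is Lemma \ref{lem:growth} for $\Sigma^{1/2}\tau\Sigma^{1/2}$, restricted to the range of $\Sigma$.

For \eqref{eq:eigen}, let $j\leq N=\dim F$ and $M=\wedge^j\tau_F$. Let $\Lambda$ be the largest eigenvalue of $(\E M)^{-1/2}M(\E M)^{-1/2}$. Lemma \ref{lem:growth} gives $\E\Lambda^r\leq N^jr^{jr}$. Lemma \ref{lem:det} says that the quadratic form of $\E M$ is at most $C^j$ on every decomposable unit $j$-vector. Testing $M\leq\Lambda\,\E M$ on the exterior product of the top $j$ eigenvectors of $\tau_F$, we find $\lambda_j(\tau_F)^j\leq C^j\Lambda$. Hence $\|\lambda_j(\tau_F)\|_{jr}\leq CrN^{1/r}$, and we choose $r=\log(eN)+q/j$.

For \eqref{eq:trace}, let $j=\lceil q\rceil$ and $\lambda_l=\lambda_l(\tau^{1/2}\Sigma\tau^{1/2})$. Denote by $e_j$ the $j$-th elementary symmetric function of the eigenvalues. Summing over ordered $j$-tuples of distinct indices shows that $(\sum_{l\geq j}\lambda_l)^j\leq j!\,e_j(\Sigma^{1/2}\tau\Sigma^{1/2})$. Expanding in principal minors in an eigenbasis of $\Sigma$ and using Lemma \ref{lem:det}, we get
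$$\E\Big(\sum_{l\geq j}\lambda_l\Big)^j\leq C^jj!\,e_j(\Sigma)\leq(C\tr\Sigma)^j.$$
The remaining sum $\sum_{l<j}\lambda_l$ is monotone and subadditive as a function of $\Sigma$. Let $P$ be the projection onto the top $\min\{j^4,n\}$ eigenvectors of $\Sigma$ and let $\Sigma_2=(I-P)\Sigma$. Then $\Sigma\leq\|\Sigma\|_\op P+\Sigma_2$ and $\|\Sigma_2\|_\HS\leq j^{-2}\tr\Sigma$. By \eqref{eq:eigen}, the first summand contributes in $L_q$ at most
$$C\|\Sigma\|_\op\sum_{l<j}\big(\log(ej^4)+q/l\big)\leq Cq\log q\,\|\Sigma\|_\op.$$
By \eqref{eq:schatten} with $r=j$, the second contributes at most $j\cdot j\|\Sigma_2\|_\HS\leq\tr\Sigma$.
\hfill$\Box$

\medskip

\noindent{\it Proof of Corollary \ref{cor:norms}.}
Given $\tau$, we have $Y\prec\|\tau\|_\op^{1/2}G$. Use this for each of the independent vectors in \eqref{eq:dom}, together with the bound $\E\|\tau\|_\op\leq C\log en$ from \eqref{eq:eigen}.
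\hfill$\Box$

\section{Moments of polynomials}\label{sec:mom}

Conditionally on the mixing matrices, the right-hand side of \eqref{eq:dom} is a sum of Gaussian chaoses, to which \eqref{eq:latala} applies. We therefore need to know how $\|T\|_\cP$ changes when $\tau^{1/2}$ acts on one index of $T$.

Fix $T\in(\R^n)^{\otimes k}$, a partition $\cP=\{B,B_1,\ldots,B_m\}$ and an index $i\in B$. For nonempty $I\subseteq\{1,\ldots,m\}$, let $\cP_I$ be obtained by merging $B$ with all the blocks $B_l$, $l\in I$. If $|B|\geq2$, let $\cP^i$ be obtained by splitting $B$ into $\{i\}$ and $B\setminus\{i\}$.

Let $y=(y_1,\ldots,y_m)$ range over the product of the unit balls of the spaces $(\R^n)^{\otimes B_l}$. Contracting $T$ with $y$ gives a tensor indexed by $B$, which we view as a matrix $a_y$ with row index $i$. Then $\|T\|_\cP=\sup_y\|a_y\|_\HS$ and, if $|B|\geq2$, $\|T\|_{\cP^i}=\sup_y\|a_y\|_\op$.

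We use the entropy estimate of Lata\l a \cite[Corollary~2]{Lat06}. For $q\geq1$, it provides a net of the set $\{a_y\}$ with at most $e^{C_kq}$ elements and Hilbert--Schmidt radius at most $C_k\sum_Iq^{-|I|/2}w_I$. Here $w_I$ is the largest value of $\E\|a_y\|_\HS$ when the $y_l$, $l\in I$, are replaced by independent standard Gaussian tensors. Computing the second moment gives $w_I\leq\|T\|_{\cP_I}$. So the radius is at most $C_k\rho(q)$, where
$$\rho(q)=\sum_{I\neq\varnothing}q^{-|I|/2}\|T\|_{\cP_I}.$$

\begin{lemma}\label{lem:one}
Let $\xi=\sup_y\|\tau^{1/2}a_y\|_\HS$, the $\cP$-norm of the tensor obtained by applying $\tau^{1/2}$ to the $i$-th index of $T$. Let $q\geq p\geq2$. If $B=\{i\}$, then
\begin{equation}\label{eq:single}
\|\xi\|_p\leq C_k\big(\sqrt p\,\|T\|_\cP+p^{-k}\|T\|_\HS\big).
\end{equation}
If $|B|\geq2$, then
\begin{equation}\label{eq:block}
\|\xi\|_p\leq C_k\Big(\|T\|_\cP+\sqrt{q\log q}\,\|T\|_{\cP^i}+\sqrt{\log q}\,\rho(q)\Big).
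\end{equation}
\end{lemma}

\begin{proof}
Normalize $\|T\|_\HS=1$. View $T$ as a matrix $A$ with row index $i$ and put $\Sigma=AA^T$. Then $\tr\Sigma=1$ and $a_ya_y^T\leq\Sigma$ for all $y$. Let $F$ be spanned by the top $\min\{\lceil q^{6k}\rceil,n\}$ eigenvectors of $\Sigma$, let $P$ be the projection onto $F$, and let $\Sigma_2=(I-P)\Sigma$. We have $\|\Sigma_2\|_\op\leq q^{-6k}$ and $\|\Sigma_2\|_\HS\leq q^{-3k}$. We estimate the contributions of $Pa_y$ and $(I-P)a_y$ separately.

If $B=\{i\}$, take $q=p$. Each $a_y$ is a vector, so
$$\xi\leq\lambda_1(\tau_F)^{1/2}\|T\|_\cP+\lambda_1(\Sigma_2^{1/2}\tau\Sigma_2^{1/2})^{1/2}.$$
Thus \eqref{eq:single} follows from \eqref{eq:eigen} and \eqref{eq:schatten}.

Suppose now that $|B|\geq2$. By \eqref{eq:trace} and a union bound in $L_{2r}$, any family $\mathcal N$ of at most $e^{C_kr}$ matrices, with $r\geq p$, satisfies
\begin{equation}\label{eq:net}
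\Big\|\max_{a\in\mathcal N}\|\tau^{1/2}a\|_\HS\Big\|_p\leq C_k\max_{a\in\mathcal N}\big(\|a\|_\HS+\sqrt{r\log r}\,\|a\|_\op\big).
\end{equation}

For the matrices $Pa_y$, use the net with parameter $q$. By \eqref{eq:net}, its points account for the first two terms of \eqref{eq:block}. The difference $b$ between $Pa_y$ and a suitable net point has range in $F$, and satisfies $\|b\|_\HS\leq C_k\rho(q)$ and $\|b\|_\op\leq2\|T\|_{\cP^i}$. With $j=\lceil q\rceil$,
$$\|\tau^{1/2}b\|_\HS^2\leq\lambda_j(\tau_F)\|b\|_\HS^2+\|b\|_\op^2\sum_{l<j}\lambda_l(\tau_F).$$
By \eqref{eq:eigen}, the two random factors have $L_p$ norms at most $C_k\log q$ and $C_kq\log q$, respectively. This part therefore obeys \eqref{eq:block}.

For the matrices $(I-P)a_y$, use the finer net with parameter $r=q^{4k}$. Since $\|(I-P)a_y\|_\op\leq q^{-3k}$, the net points contribute at most $C_k(\|T\|_\cP+q^{-k/2})$ by \eqref{eq:net}. Now the differences satisfy $\|b\|_\HS\leq C_kq^{-2k}$ and $bb^T\leq4\Sigma$. Taking inverses on the range of $\Sigma$, we have
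$$\|\Sigma^{-1/4}bb^T\Sigma^{-1/4}\|_\HS^2=\tr\big(\Sigma^{-1/2}bb^T\Sigma^{-1/2}\,bb^T\big)\leq4\|b\|_\HS^2.$$
Hence $\|\tau^{1/2}b\|_\HS^2\leq2w^{1/2}\|b\|_\HS$, where
$$w=\|\Sigma^{1/4}\tau\Sigma^{1/4}\|_\HS^2=\big\langle(\tau\otimes\tau)\Sigma^{1/2},\Sigma^{1/2}\big\rangle.$$
This is a scalar weight of order $2$, and $\E w\leq4$ by \eqref{eq:schatten}. Lemma \ref{lem:growth} gives $\|w\|_p\leq4p^2$, so the differences contribute at most $C_k(pq^{-2k})^{1/2}\leq C_kq^{-k/2}$. To finish, note that $q^{-k/2}\leq\rho(q)$ if $m\geq1$, while $\|T\|_\cP=1$ if $m=0$.
\end{proof}

The logarithms in \eqref{eq:block} do not multiply the main term. They will be absorbed, because splitting off a singleton costs only slightly more than $\sqrt p$, whereas \eqref{eq:moments} allows $p$.

\medskip

\noindent{\it Proof of Theorem \ref{thm:moments}.}
By Theorem \ref{thm:dom}, it suffices to show that every $T\in(\R^n)^{\otimes k}$ satisfies
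$$\|T(Y_1,\ldots,Y_k)\|_p\leq C_kH,\qquad H=\max_\cP p^{\frac{|\cP|+s(\cP)}2}\|T\|_\cP.$$
Write $Y_i=\tau_i^{1/2}G_i$. For $U\subseteq\{1,\ldots,k\}$, let $T_U$ be the random tensor obtained by applying $\tau_i^{1/2}$ to the $i$-th index of $T$ for each $i\in U$. Let $s(\cP,U)$ count the singleton blocks $\{i\}$ of $\cP$ with $i\notin U$. Put $\e=1/(2k)$ and $\delta_U=(k-|U|)\e\leq1/2$, and define
$$M(\cP,U)=p^{|\cP|/2+\delta_Us(\cP,U)}\big\|\,\|T_U\|_\cP\big\|_p.$$
We prove by induction on $|U|$ that $M(\cP,U)\leq C_kH$ for all $\cP$. The case $U=\{1,\ldots,k\}$ gives the theorem, by \eqref{eq:latala} applied conditionally on $\tau_1,\ldots,\tau_k$.

Suppose first that every $i\in U$ is a singleton of $\cP$; this includes $U=\varnothing$. By \eqref{eq:schatten} for matrices of rank one and the triangle inequality, $\|\tr(\tau\Sigma)\|_p\leq p\tr\Sigma$. So each $\tau_i^{1/2}$ increases the $L_p$ norm of a Hilbert--Schmidt norm by a factor at most $\sqrt p$. Using \eqref{eq:single} for the elements of $U$ in turn, we get
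$$\big\|\,\|T_U\|_\cP\big\|_p\leq C_kp^{|U|/2}\big(\|T\|_\cP+p^{-k}\|T\|_\HS\big).$$
Since $|\cP|/2+\delta_Us(\cP,U)+|U|/2\leq(|\cP|+s(\cP))/2\leq k$, it follows that $M(\cP,U)\leq C_kH$.

Otherwise some $i\in U$ belongs to a block with at least two elements. Let $U'=U\setminus\{i\}$ and $q=p^{1+2\delta_U+\e}$. Apply \eqref{eq:block} to $T_{U'}$, conditionally on the matrices $\tau_l$ with $l\neq i$, and take $L_p$ norms. We have
$$\sqrt{q\log q}\leq C_kp^{1/2+\delta_{U'}},\qquad q^{-|I|/2}\sqrt{\log q}\leq C_kp^{-(1/2+\delta_U)|I|}.$$
Moreover $|\cP^i|=|\cP|+1$ and $s(\cP^i,U')\geq s(\cP,U)+1$, while $|\cP_I|=|\cP|-|I|$ and $s(\cP_I,U')\geq s(\cP,U)-|I|$. Therefore
$$M(\cP,U)\leq C_k\Big(M(\cP,U')+M(\cP^i,U')+\sum_{I\neq\varnothing}M(\cP_I,U')\Big),$$
and the induction hypothesis completes the proof.
\hfill$\Box$

\begin{remark}\label{rem:sharp}
To see that the exponents in \eqref{eq:moments} are optimal, fix a partition $\cP$ of $\{1,\ldots,d\}$. Take independent standard Gaussian variables $g_{i,l}$ and symmetric exponential variables $\eta_i$ of variance one, and consider
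$$f_N=\prod_{\{i\}\in\cP}\eta_i\cdot\prod_{B\in\cP,\ |B|\geq2}\Big(\frac1{\sqrt N}\sum_{l=1}^N\prod_{i\in B}g_{i,l}\Big).$$
By the central limit theorem, $\liminf_{N\to\infty}\|f_N\|_p\geq c_dp^{(|\cP|+s(\cP))/2}$. The derivatives of $f_N$ of order less than $d$ have mean zero. The tensor $\nabla^df_N$ is the sum of the $d!$ permutations of a tensor $T$ with $\|T\|_\HS=1$. If a partition $\mathcal Q$ splits a block of $\cP$, then flattening $T$ along a suitable block of $\mathcal Q$ gives $\|T\|_{\mathcal Q}\leq N^{-1/2}$. So, as $N\to\infty$, the only terms of \eqref{eq:moments} that survive come from permuted copies of $\cP$ and from strictly coarser partitions. The latter have smaller exponents. Hence the common exponent of the partitions with the same block sizes as $\cP$ cannot be lowered.
\end{remark}

\begin{thebibliography}{BGVV14}

\bibitem[AL12]{AL12}
R.~Adamczak and R.~Lata{\l}a.
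\newblock Tail and moment estimates for chaoses generated by symmetric random variables with logarithmically concave tails.
\newblock {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 48(4):1103--1136, 2012.

\bibitem[AW15]{AW15}
R.~Adamczak and P.~Wolff.
\newblock Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order.
\newblock {\em Probab. Theory Related Fields}, 162:531--586, 2015.

\bibitem[BGVV14]{BGVV14}
S.~Brazitikos, A.~Giannopoulos, P.~Valettas, and B.-H. Vritsiou.
\newblock {\em Geometry of isotropic convex bodies}.
\newblock American Mathematical Society, 2014.

\bibitem[BK16]{BK16}
S.~Beigi and C.~King.
\newblock Hypercontractivity and the logarithmic Sobolev inequality for the completely bounded norm.
\newblock {\em J. Math. Phys.}, 57:015206, 2016.

\bibitem[BK26]{BK26}
K.~Balasubramanian and S.~Kasiviswanathan.
\newblock A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures.
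\newblock Preprint, arXiv:2610.07728, 2026.

\bibitem[BKL26]{BKL26}
P.~Bizeul, B.~Klartag, and J.~Lehec.
\newblock Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture.
\newblock Preprint, arXiv:2610.05474, 2026.

\bibitem[Caf90]{Caf90}
L.~A. Caffarelli.
\newblock Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation.
\newblock {\em Ann. of Math.}, 131(1):135--150, 1990.

\bibitem[CK15]{CK15}
D.~Cordero-Erausquin and B.~Klartag.
\newblock Moment measures.
\newblock {\em J. Funct. Anal.}, 268(12):3834--3866, 2015.

\bibitem[CK26]{CK26}
Y.~Chen and B.~Klartag.
\newblock Digesting the proof of the sharp thin-shell inequality.
\newblock Preprint, arXiv:2607.23307, 2026.

\bibitem[EL14]{EL14}
R.~Eldan and J.~Lehec.
\newblock Bounding the norm of a log-concave vector via thin-shell estimates.
\newblock In {\em Geometric aspects of functional analysis}, Lecture Notes in Math. 2116, pages 107--122. Springer, 2014.

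\bibitem[ENT18]{ENT18}
A.~Eskenazis, P.~Nayar, and T.~Tkocz.
\newblock Gaussian mixtures: entropy and geometric inequalities.
\newblock {\em Ann. Probab.}, 46(5):2908--2945, 2018.

\bibitem[Fat19]{Fat19}
M.~Fathi.
\newblock Stein kernels and moment maps.
\newblock {\em Ann. Probab.}, 47(4):2172--2185, 2019.

\bibitem[GM11]{GM11}
O.~Gu\'edon and E.~Milman.
\newblock Interpolating thin-shell and sharp large-deviation estimates for isotropic log-concave measures.
\newblock {\em Geom. Funct. Anal.}, 21(5):1043--1068, 2011.

\bibitem[IHV20]{IHV20}
P.~Ivanisvili, R.~van Handel, and A.~Volberg.
\newblock Rademacher type and Enflo type coincide.
\newblock {\em Ann. of Math.}, 192(2):665--678, 2020.

\bibitem[KL25]{KL25}
B.~Klartag and J.~Lehec.
\newblock Thin-shell bounds via parallel coupling.
\newblock Preprint, arXiv:2507.15495, 2025.

\bibitem[Kla14]{Kla14}
B.~Klartag.
\newblock Logarithmically-concave moment measures I.
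\newblock In {\em Geometric aspects of functional analysis}, Lecture Notes in Math. 2116, pages 231--260. Springer, 2014.

\bibitem[Kol14]{Kol14}
A.~V. Kolesnikov.
\newblock Hessian metrics, $CD(K,N)$-spaces, and optimal transportation of log-concave measures.
\newblock {\em Discrete Contin. Dyn. Syst.}, 34(4):1511--1532, 2014.

\bibitem[Lat06]{Lat06}
R.~Lata{\l}a.
\newblock Estimates of moments and tails of Gaussian chaoses.
\newblock {\em Ann. Probab.}, 34(6):2315--2331, 2006.

\bibitem[Let26]{Let26}
B.~Letwin.
\newblock The KLS constant is $O(\log^{1/4}n)$.
\newblock Preprint, arXiv:2607.24164, 2026.

\bibitem[Lie73]{Lie73}
E.~H. Lieb.
\newblock Convex trace functions and the Wigner--Yanase--Dyson conjecture.
\newblock {\em Adv. Math.}, 11:267--288, 1973.

\bibitem[LJL20]{LJL20}
H.~Li, M.~Junge, and N.~LaRacuente.
\newblock Graph H\"ormander systems.
\newblock Preprint, arXiv:2006.14578, 2020.

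\bibitem[LW08]{LW08}
R.~Lata{\l}a and J.~O. Wojtaszczyk.
\newblock On the infimum convolution inequality.
\newblock {\em Studia Math.}, 189(2):147--187, 2008.

\bibitem[Mil26]{Mil26}
E.~Milman.
\newblock Presenting a simple proof of the KLS theorem via the moment map.
\newblock Preprint, arXiv:2612.30976, 2026.

\bibitem[Pao06]{Pao06}
G.~Paouris.
\newblock Concentration of mass on convex bodies.
\newblock {\em Geom. Funct. Anal.}, 16(5):1021--1049, 2006.

\bibitem[Pis86]{Pis86}
G.~Pisier.
\newblock Probabilistic methods in the geometry of Banach spaces.
\newblock In {\em Probability and analysis}, Lecture Notes in Math. 1206, pages 167--241. Springer, 1986.

\bibitem[SZ26]{SZ26}
Z.~Song and X.~Zhang.
\newblock An $O(1)$ bound for the KLS constant.
\newblock Preprint, arXiv:2610.01447, 2026.

\bibitem[Wan14]{Wan14}
F.-Y. Wang.
\newblock {\em Analysis for diffusion processes on Riemannian manifolds}.
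\newblock World Scientific, 2014.

\bibitem[Zha26]{Zha26}
H.~Zhang.
\newblock Weak and strong moments of log-concave measures.
\newblock Preprint, arXiv:2611.18867, 2026.

\end{thebibliography}

\end{document}
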